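\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\aaa}{\mathfrak{a}}
\newcommand{\bbb}{\mathfrak{b}}
\newcommand{\ccc}{\mathfrak{c}}
\newcommand{\ddd}{\mathfrak{d}}
\newcommand{\eee}{\mathfrak{e}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\newcommand{\la}{\lessapprox}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\spin}{spin}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\vol}{vol}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem*{definition}{Definition}

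\title{\sffamily\bfseries Unconditional joint distribution of spins}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Koymans and Milovic proved that the spins of a prime ideal are jointly equidistributed, assuming a conjecture on short character sums. We remove this assumption, and keep a power saving, for a class of sets of automorphisms of arbitrarily large size. In particular, two spins are independent whenever the automorphisms have order at least $3$ and generate different subgroups. This answers a question of Friedlander, Iwaniec, Mazur and Rubin unconditionally for cyclic fields of even degree.
\end{abstract}

\section{Introduction}
The Chebotarev Density Theorem describes how prime ideals split in a fixed extension. It says little when the extension is built from the prime itself. A basic example is the spin, introduced by Friedlander, Iwaniec, Mazur and Rubin \cite{FIMR}. Let $K/\Q$ be Galois of degree $n$, and suppose for now that $K$ is totally real and that its totally positive units are squares. If $\sigma\in\Gal(K/\Q)$ and $\pp$ is an odd prime ideal with a totally positive generator $\pi$, then
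\[
\spin(\sigma,\pp)=\leg{\pi}{\sigma\pi}
\]
records the splitting of $\sigma\pp$ in $K(\sqrt\pi)$.

It is shown in \cite{FIMR} that $\spin(\sigma,\pp)$ oscillates if $\sigma$ generates $\Gal(K/\Q)$, $n\geq3$, and Conjecture $C_n$ holds. This conjecture asks for a power saving in sums of a real character of modulus $q$ over arbitrary intervals of length $q^{1/n}$. Burgess's bound \cite{Bu} gives $C_3$, and the conjecture is open for $n\geq4$. The same authors asked for the joint distribution of $\spin(\sigma,\pp)$ and $\spin(\sigma^2,\pp)$ \cite[p.~744]{FIMR}.

Koymans and Milovic \cite{KM} gave a conditional answer. They attach a joint spin $s_\pp$ to each non-empty $S\subset\Gal(K/\Q)$ with $S\cap S^{-1}=\emptyset$. In the setting above, its simplest form is $\prod_{\sigma\in S}\spin(\sigma,\pp)$, and Section~\ref{sDef} has the general definition. Their main theorem gives a power saving in $\sum s_\pp$ under Conjecture $C_{|S|n}$. For $|S|\geq2$ this requires cancellation in intervals of length $q^{1/10}$ or less. Later work that builds on it, such as \cite{CMM,FU}, makes assumptions of the same kind. Unconditional results are known for certain related symbols over fields of small degree \cite{FI,Ko,Me}. To our knowledge, no case of the theorem of Koymans and Milovic with $|S|\geq2$ has been proved unconditionally. We prove it for the following sets.

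\begin{definition}
A non-empty set $S\subset\Gal(K/\Q)$ is \emph{admissible} if it can be ordered as $\sigma_1,\dots,\sigma_t$ so that, with $G_i=\langle\sigma_1,\dots,\sigma_i\rangle$ and $G_0=1$,
\begin{itemize}
\item[(i)] every $\sigma_i$ has order at least $3$ and lies outside $G_{i-1}$;
\item[(ii)] $\langle\sigma_i\rangle\cap G_{i-1}=1$ for all $i$ with at most two exceptions.
\end{itemize}
\end{definition}

\begin{theorem}\label{tMain}
Let $K/\Q$ be Galois of degree $n$. If $K$ is totally real, assume that its totally positive units are squares. Let $S$ be admissible and define $s_\aaa$ by \eqref{eDef}. There is $\theta>0$, depending only on $n$, such that for $X\geq2$
\[
\sum_{\substack{\N\pp\leq X\\ \pp\text{ prime}}}s_\pp\ll X^{1-\theta}.
\]
The implied constant depends only on $K$ and on the function $\psi$ in \eqref{eDef}.
\end{theorem}

Admissible sets satisfy $S\cap S^{-1}=\emptyset$. The following sets of elements of order at least $3$ are admissible:
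\begin{itemize}
\item every pair $\{\sigma,\tau\}$ with $\langle\sigma\rangle\neq\langle\tau\rangle$;
\item every triple satisfying (i), for instance $\{\sigma^4,\sigma^2,\sigma\}$ if $4$ divides the order of $\sigma$;
\item every basis of an abelian subgroup, whatever its rank.
\end{itemize}
If $\Gal(K/\Q)$ is $\Z/6$, $\Z/4\times\Z/2$ or dihedral of order $12$, then all the sets considered in \cite{KM} are admissible. Theorem~\ref{tMain} has the following consequence for densities.

\begin{theorem}\label{tDens}
Let $K/\Q$ be a totally real Galois extension whose totally positive units are squares, and let $\{\sigma_1,\dots,\sigma_t\}$ be admissible. For any $e_1,\dots,e_t\in\{\pm1\}$, the principal prime ideals $\pp$ with $\spin(\sigma_i,\pp)=e_i$ for all $i$ have natural density $2^{-t}$ among all principal prime ideals.

In particular, if $\Gal(K/\Q)=\langle\sigma\rangle$ has even order $n\geq6$, then $\spin(\sigma,\pp)$ and $\spin(\sigma^2,\pp)$ are independent and equidistributed.
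\end{theorem}

One would like Theorem~\ref{tMain} for every $S$ with $S\cap S^{-1}=\emptyset$, and we have not proved this. The first missing case is a pair of generators of the same cyclic group. Thus the question of \cite{FIMR} for odd $n$ remains conditional, as does the application to governing fields in \cite{KM}. Our exponent $\theta$ is very small.

We now describe the proof. As in \cite{FIMR,KM}, the joint spin restricts to a character on a line $\xi+\Z$, with modulus $\prod_{\sigma\in S}(\xi-\sigma\xi)$. We do not estimate the character sum on every line. In Section~\ref{sSmooth} we multiply by small elements of suitable subfields, and so move almost every integer of $K$ onto lines whose modulus has a large smooth part. The modulus may still have up to two large factors about which we know nothing. In Section~\ref{sLines} we cancel these factors against the same factors on other lines. Only smooth moduli are then left.

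Several ingredients come from earlier work. Smooth moduli are treated by the $q$-analogue of van der Corput's method \cite{HB1,GR}. Its use along lines in a number field appears in work on large prime factors of polynomials \cite{HB2,Lee}. Lemma~\ref{lWeight} produces smooth values of an incomplete norm form. It is related to the bilinear estimates of Heath-Brown \cite{HB3} and Maynard \cite{Ma}, and to Lachand's theorem on binary cubic forms \cite{La}. Lemma~\ref{lFree} is a simple concatenation argument in the sense of Tao and Ziegler \cite{TZ}, and Lemma~\ref{lHalf} sums over shortest vectors as Daniel \cite{Da} does. In Section~\ref{sLines}, the variation of the step is borrowed from Burgess, and the matching of large factors is modelled on the large prime variation of index calculus.

\section{Prerequisites}
Fix $K$ and an admissible set $S=\{\sigma_1,\dots,\sigma_t\}$. Write $\OO=\OO_K$, let $\N$ be the absolute norm, and put
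\[
\Delta_i\xi=\xi-\sigma_i\xi.
\]
We call $i$ \emph{free} if $\langle\sigma_i\rangle\cap G_{i-1}=1$. Thus $1$ is free, and at most two indices are not. Let $|x|$ be the largest absolute value of a conjugate of $x$. This extends to a norm on $K_\R=K\otimes\R$, and we put $B(Y)=\{x\in\OO:|x|\leq Y\}$. The symbol $\E$ denotes an average. Implied constants may depend on $K$ and $\psi$.

\subsection{Quadratic residue symbols and reciprocity}
If $K$ is totally complex, all its non-zero elements count as totally positive. Let $\ell\geq1$ be an integer, let $\beta\in\OO$ be totally positive and coprime to $2\ell$, and let $y\in\OO$ be non-zero. If $\mathfrak y$ is the part of $(y)$ coprime to $2\ell$, Hilbert reciprocity gives
\begin{equation}\label{eRec}
\leg{y}{\beta}=\leg{\beta}{\mathfrak y}\prod_{v\mid2\ell}(y,\beta)_v.
\end{equation}
Both sides vanish if $y$ and $\beta$ have a common factor. For fixed $y$, the product over $v$ depends only on $\beta\bmod8\ell$.

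For odd totally positive $\alpha\in\OO$ put
\[
J(\alpha)=\prod_{i=1}^t\leg{\alpha}{\sigma_i\alpha}.
\]
If $h\geq1$ is an integer and all $\Delta_i\xi$ are non-zero, let $\qq(\xi,h)$ be the part of the ideal $\prod_i(\Delta_i\xi)$ coprime to $2h$.

\begin{lemma}\label{lLine}
Let $\lambda\in\OO$ be non-zero, let $\ell=\N\lambda$, and let $h$ be a positive multiple of $8\ell^2$. Let $\alpha\in\OO$ be coprime to $2\ell$, put $\xi=\lambda\alpha$, and suppose that all $\Delta_i\xi$ are non-zero. Then there is $c\in\{0,\pm1\}$ such that
\[
J(\alpha+uh/\lambda)=c\leg{\xi+uh}{\qq(\xi,h)}
\]
for all $u\in\Z$ for which $\alpha+uh/\lambda$ is totally positive.
\end{lemma}

\begin{proof}
Put $\alpha_u=\alpha+uh/\lambda$, so that $\alpha_u\equiv\alpha\bmod8\ell$. Let $\mathfrak y$ be the part of $(\Delta_i\xi)$ coprime to $2\ell$. We have $\lambda\alpha_u\equiv\Delta_i\xi\bmod\sigma_i\alpha_u$ and $\sigma_i(\lambda\alpha_u)\equiv\xi+uh\bmod\mathfrak y$. By \eqref{eRec},
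\[
\leg{\alpha_u}{\sigma_i\alpha_u}=\leg{\lambda\,\Delta_i\xi}{\sigma_i\alpha_u}=\pm\leg{\sigma_i\alpha_u}{\mathfrak y}=\pm\leg{\xi+uh}{\mathfrak y},
\]
with signs independent of $u$. The primes of $\mathfrak y$ that divide $h$ contribute a constant. Now take the product over $i$.
\end{proof}

\subsection{Definition of joint spin}\label{sDef}
We use the definition of \cite[Section~2.3]{KM}. Let $F$ be the integer fixed in \cite[Section~2.2]{KM}. It depends only on $K$ and is divisible by $8$. Let $\psi:(\OO/F\OO)^\times\to\mathbb C$ be invariant under multiplication by squares of units, and extend it by zero. Fix a complement $V_K$ to the torsion subgroup of $\OO^\times$. For a non-zero ideal $\aaa$ put
\begin{equation}\label{eDef}
s_\aaa=\sum_\alpha\psi(\alpha)J(\alpha),
\end{equation}
where $\alpha$ runs over the totally positive generators of $\aaa$ modulo $V_K^2$. We take $s_\aaa=0$ if $\aaa$ is not coprime to $F$.

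The standard construction \cite[Chapter~VI, \S3]{Lang} gives a cone $\mathcal F$ that is a fundamental domain for $V_K^2$ acting on the totally positive part of $K_\R^\times$. Its part of norm at most $X$ is $\mathcal F(X)=X^{1/n}\mathcal F(1)$, where $\mathcal F(1)$ is bounded and has Lipschitz parametrizable boundary. So for $1\leq\rho\leq X^{1/n}$, only $O(\rho X^{1-1/n})$ points of $\OO$ lie within distance $\rho$ of the boundary of $\mathcal F(X)$.

\subsection{Lattice points}
Normalize volume so that $\OO$ has covolume $1$. Let $\Lambda\subset\OO$ be a subgroup of finite index $I$, with successive minima $\rho_1\leq\dots\leq\rho_n$. Let $\mathcal C\subset K_\R$ be convex of diameter $O(Y)$, where $Y\geq1$. Davenport's lemma \cite{Dav}, applied in a reduced basis, gives
\begin{equation}\label{eLat}
|\mathcal C\cap(x_0+\Lambda)|=\frac{\vol\mathcal C}{I}+O\Big(\sum_{0\leq j<n}\frac{Y^j}{\rho_1\cdots\rho_j}\Big).
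\end{equation}
The error is always $O(Y^{n-1})$. It is $O((Y/\rho_1)^{n-1})$ if $\rho_1\ll Y$, and $O(Y^{n-1}\rho_n/I)$ if $\rho_n\ll Y$. All successive minima of an ideal $\aaa$ are $\asymp(\N\aaa)^{1/n}$. If $\aaa$ is principal, it has a generator whose conjugates all have this size.

For a function $b$ on $\OO$ define
\[
\disc_Y(b)=Y^{-n}\sup\Big|\sum_{x\in\mathcal C\cap(x_0+\Lambda)}b(x)\Big|.
\]
The supremum is over all convex $\mathcal C\subset\{|x|\leq Y\}$, all $x_0\in\OO$ and all $\Lambda\subset\OO$ of finite index.

\subsection{Short character sums}
Let $H$ be large. Throughout the proof we use the parameters
\[
P=H^{1/(100n^2)},\quad T=\lceil P^3\rceil,\quad R=P^{1/(2n+1)},\quad A=R^{\epsilon},\quad H_0=H/A^t.
\]
Factors $A^{O(1)}$ will occur, with exponents bounded in terms of $n$. We fix $\epsilon=\epsilon(n)>0$ so small that all of them are at most $R^{1/8}$. We write $f\la g$ for $|f|\ll g(\log H)^{O(1)}$.

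A \emph{point} is a pair $(p,a)$ with $p\in[P,2P^2]$ prime and $a\in\Z/p\Z$. For a finite set $z$ of points put
\[
\chi_z(u)=\prod_{(p,a)\in z}\leg{u+a}{p},
\]
where any vanishing Legendre symbol is replaced by $1$. Then $\chi_z\chi_{z'}=\chi_{z+z'}$, where $z+z'$ is the symmetric difference. The following standard estimate takes the place of Conjecture $C_n$.

\begin{lemma}\label{lVdC}
If $1\leq|z|\leq\nu$, then $\E_{1\leq u\leq T}\chi_z(u)\ll_\nu P^{-2^{-\nu}}$.
\end{lemma}

\begin{proof}
Write $\chi_z=f_0\cdots f_j$ with $j<\nu$, where $f_i$ collects the points above $p_i$ and the primes $p_i$ are distinct. Put $U=\lceil P^{1/2}\rceil$. Shifting $u$ by $p_id$ with $1\leq d\leq U$ fixes every function of period $p_i$, and changes the average of a bounded function by $O(P^{-1/2})$. For $i=1,\dots,j$ in turn, average over these shifts and remove the factors of period $p_i$ by Cauchy--Schwarz. This gives
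\[
\Big|\E_u\chi_z(u)\Big|^{2^j}\ll P^{-1/2}+\E_{1\leq d_{i,0},d_{i,1}\leq U}\Big|\E_u\prod_{\omega\in\{0,1\}^j}f_0\Big(u+\sum_{i=1}^jp_id_{i,\omega_i}\Big)\Big|.
\]
Consider the residues $a+\sum_ip_id_{i,\omega_i}\bmod p_0$, for $(p_0,a)\in z$ and $\omega\in\{0,1\}^j$. They are distinct for all but a proportion $O(1/U)$ of the tuples $d$. In that case Weil's bound shows that the inner average is $O(p_0^{-1/2}+p_0/T)$.
\end{proof}

\subsection{The sieve}
Our task is to prove the following estimate for linear sums.

\begin{prop}\label{pLinear}
There is $\eta>0$, depending only on $n$, such that uniformly in the non-zero ideal $\mm$
\[
\sum_{\N\aaa\leq X,\ \mm\mid\aaa}s_\aaa\ll X^{1-\eta}.
\]
\end{prop}

The bilinear sums need no new work. For $K$ as in Theorem~\ref{tMain} and $S\cap S^{-1}=\emptyset$, it is proved unconditionally in \cite[Section~4]{KM} that
\[
\sum_{\N\aaa\leq x}\sum_{\N\bbb\leq y}v_\aaa w_\bbb s_{\aaa\bbb}\ll_\varepsilon\big(x^{-1/(6n)}+y^{-1/(6n)}\big)(xy)^{1+\varepsilon}
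\]
for all $\varepsilon>0$ and all coefficients with $|v_\aaa|,|w_\bbb|\leq1$. By \cite[Proposition~5.2]{FIMR}, this bound and Proposition~\ref{pLinear} imply
\[
\sum_{\N\pp\leq X}s_\pp\ll_\varepsilon X^{1-\eta/(12n+1)+\varepsilon}.
\]
So Theorem~\ref{tMain} follows from Proposition~\ref{pLinear}, which we prove in Section~\ref{sLinear}.

\section{Smooth moduli}\label{sSmooth}
Call $\xi\in B(H)$ \emph{good} if all $\Delta_i\xi$ are non-zero and there are ideals $\ddd_i\mid\Delta_i\xi$ such that
\begin{itemize}
\item $\prod_i\N\ddd_i$ is a product of distinct primes in $[P,2P^2]$ that split completely in $K$;
\item $\N\ddd_i\geq c_0(H/P)^n$ if $i$ is free, and $\N\ddd_i\geq c_0(H/P)^{n/2}$ otherwise.
\end{itemize}
Here $c_0>0$ is a sufficiently small constant depending on $K$.

Let $L_i$ be the fixed field of $G_{i-1}$. It is not fixed pointwise by $\sigma_i$, so $[L_i:\Q]\geq2$. Let $\mathcal A_i$ be the set of $\lambda\in L_i\cap B(A)$ for which $|\N_{L_i/\Q}\lambda|$ is a prime at least $A$. The prime ideal theorem for the principal class shows that $\mathcal A_i$ has density $\gg1/\log A$ in $L_i\cap B(A)$. Hence a non-zero polynomial of bounded degree, in the coordinates of boundedly many elements of $L_i$, vanishes on a proportion $\la1/A$ of the tuples from $\mathcal A_i$.

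The next proposition shows that almost every $\alpha$ has many good multiples.

\begin{prop}\label{pWeights}
There are functions $W_1,\dots,W_t:\OO\to\R_{\geq0}$ with the following properties.
\begin{itemize}
\item[(a)] $W_i(\xi)$ depends only on $\Delta_i\xi$, and $W_i\la1$ on $B(H)$.
\item[(b)] If $\alpha\in B(H_0)$, $\lambda_i\in\mathcal A_i$ and $\prod_iW_i(\lambda_1\cdots\lambda_i\alpha)\neq0$, then $\lambda_1\cdots\lambda_t\alpha$ is good.
\item[(c)] We have
\[
\sum_{\alpha\in B(H_0)}\Big|\E_{\lambda_1\in\mathcal A_1,\dots,\lambda_t\in\mathcal A_t}\prod_{i=1}^tW_i(\lambda_1\cdots\lambda_i\alpha)-1\Big|\la H_0^nA^{-1/(4n)}.
\]
\end{itemize}
\end{prop}

We first choose the ideals to be used. List the rational primes that split completely in the Hilbert class field of $K$ in increasing order, and distribute them cyclically among classes $\nu=1,\dots,2t$. For $P\leq D\leq H^n$ put $j=\lfloor\log D/\log P\rfloor$. Let $\mathcal D_\nu(D)$ be the set of products of $j$ prime ideals that lie above distinct primes of class $\nu$ in $[D^{1/j},2D^{1/j}]$. These ideals are principal and have norm $\asymp D$, and $D\la|\mathcal D_\nu(D)|$. A non-zero element of $B(H^2)$ lies in only $O(1)$ of them. The weight $W_i$ will use only the classes $2i-1$ and $2i$.

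In the next three lemmas $i$ is fixed. We write $\sigma=\sigma_i$ and $\Delta=\Delta_i$. Let $r\geq3$ be the order of $\sigma$ and let $k$ be its fixed field.

\subsection{Free indices}
\begin{lemma}\label{lWeight}
There is a function $W:\OO\to\R_{\geq0}$, depending only on $\Delta\xi$, such that $W\la1$ on $B(H)$ and
\[
\disc_H(W-1)\la R^{-1/4}.
\]
If $W(\xi)\neq0$, then $\Delta\xi$ is non-zero and is divisible by an ideal of norm $\gg(H/P)^n$, which is a product of one ideal from a set $\mathcal D_{2i}(\cdot)$ and one from a set $\mathcal D_{2i-1}(\cdot)$.
\end{lemma}

\begin{proof}
Put $m=n-n/r$ and $D=(H/R)^m$. The $\OO_k$-module $\mathcal L=\Delta\OO$ has rank $m$ over $\Z$ and spans the kernel of $\mathrm{Tr}_{K/k}$. For $\ddd\in\mathcal D_{2i}(D)$, the Chinese Remainder Theorem shows that $\Delta$ maps $\OO$ onto $\OO/\ddd$. So $\Gamma_\ddd=\{\xi\in\OO:\Delta\xi\in\ddd\}$ has index $\N\ddd$ in $\OO$, and $\mathcal L\cap\ddd$ has index $\N\ddd$ in $\mathcal L$.

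Discard those $\ddd$ for which $\mathcal L\cap\ddd$ has a non-zero vector of length at most $H/(R(\log H)^C)$. We discard $O(D(\log H)^{-Cm})$ ideals, so at least half remain if $C$ is a large constant. Call the remaining set $\mathcal D$. For $\ddd\in\mathcal D$, Minkowski's second theorem shows that all successive minima of $\mathcal L\cap\ddd$ are within a power of $\log H$ of $H/R$. Every $y\in\mathcal L$ has a preimage under $\Delta$ of length $O(|y|)$, and $\ker\Delta=\OO_k$. Hence $\rho_n(\Gamma_\ddd)\la H/R$.

For each $\ddd$ fix a generator $\delta$ with all conjugates of size $\asymp D^{1/n}$. Choose $Y\asymp H/D^{1/n}$ so that $\Delta\xi/\delta\in B(Y)$ for all $\xi\in\Gamma_\ddd\cap B(H)$. Note that $Y\gg H^{1/r}$. Put $\mathcal D'=\mathcal D_{2i-1}((Y/P)^n)$. For $x\neq0$ and $\Delta\xi\neq0$ define
\begin{gather*}
W'(x)=\E_{\eee\in\mathcal D'}\N\eee\,\one_\eee(x),\qquad W^0(\xi)=\E_{\ddd\in\mathcal D}\N\ddd\,\one_{\Gamma_\ddd}(\xi),\\
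W(\xi)=\E_{\ddd\in\mathcal D}\N\ddd\,\one_{\Gamma_\ddd}(\xi)\,W'(\Delta\xi/\delta),
\end{gather*}
and set these functions equal to zero otherwise. All three are $\la1$ on $B(H)$, and $W$ has the required support. It remains to bound its discrepancy.

\emph{Step 1: the two simpler weights.} Let $b=W'-1$ on $B(Y)\setminus\{0\}$, and let $b=0$ on the rest of $K$. We claim that
\begin{equation}\label{eSimple}
\disc_H(W^0-1)\la1/R,\qquad\disc_Y(b)\la1/P.
\end{equation}
Consider the first bound, for a subgroup $\Lambda$ of index $I$. If $I\geq R$, it follows from \eqref{eLat} and $W^0\la1$. If $I<R$, then $I$ is coprime to $\N\ddd$. So $\Gamma_\ddd\cap(x_0+\Lambda)$ is a coset of a lattice of index $I\,\N\ddd$ with $\rho_n\la IH/R$, and \eqref{eLat} gives
\[
\N\ddd\,|\mathcal C\cap\Gamma_\ddd\cap(x_0+\Lambda)|-\vol\mathcal C/I\la H^n/R.
\]
The omitted terms with $\Delta\xi=0$ contribute $O(DH^{n-m})=O(H^n/R)$. The second bound follows in the same way, since $\rho_n(\eee)\ll Y/P$.

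\emph{Step 2: shifting.} Fix $\mathcal C$, $x_0$ and $\Lambda$ as in the definition of $\disc_H$. We must show that
\[
\Sigma:=\E_{\ddd\in\mathcal D}\N\ddd\sum_{\xi\in\mathcal C\cap\Gamma_\ddd\cap(x_0+\Lambda)}b(\Delta\xi/\delta)\la H^nR^{-1/4},
\]
as $\Sigma$ is the sum of $W-W^0$ over $\mathcal C\cap(x_0+\Lambda)$. By the trivial bound we may assume that $\Lambda$ has index $I\leq R^{1/4}$.

Put $\mathbb M_\ddd=\delta^{-1}(\mathcal L\cap\ddd)\subset\OO$. Its successive minima are within a power of $\log H$ of $Y/R$, and it spans a $k$-space of dimension $r-1$. Choose $v_1,\dots,v_{r-1}\in\mathbb M_\ddd\cap B(Z)$ linearly independent over $k$, where $Z$ is independent of $\ddd$ and $Y/R\leq Z\la Y/R$. Choose $\xi_1\in\Gamma_\ddd$ with $\Delta\xi_1=\delta v_1$ and $|\xi_1|\la H/R$.

Put $U=\lceil R^{1/2}\rceil$ and shift $\xi$ by $uI\xi_1$, where $1\leq u\leq U$. The shift preserves $\Gamma_\ddd\cap(x_0+\Lambda)$ and has length $\la HR^{-1/4}$. Apply \eqref{eLat} for $\Gamma_\ddd$ to $\mathcal C$, to its translate and to their intersection. This shows that the shift changes the inner sum by $\la H^nR^{-1/4}/D$. Each value of $\Delta\xi$ arises from $O(H^{n-m})$ elements of $B(H)$. Therefore
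\begin{equation}\label{eShift}
\Sigma\la H^nR^{-1/4}+H^{n-m}\sum_{\ddd\in\mathcal D}\ \sum_{x\in\mathbb M_\ddd\cap B(Y)}\Big|\E_{u\leq U}b(x+uIv_1)\Big|.
\end{equation}

\emph{Step 3: replacing $\ddd$ by $v_1,\dots,v_{r-1}$.} The $v_j$ span $\{x\in K:\mathrm{Tr}_{K/k}(\delta x)=0\}$, so they determine $\delta$ up to $k^\times$. If $\delta/\delta'\in k$, then $\ddd\,\sigma\ddd'=\ddd'\sigma\ddd$. As $\ddd$ is coprime to $\sigma\ddd$ and $\ddd'$ to $\sigma\ddd'$, this forces $\ddd=\ddd'$. So the $v_j$ determine $\ddd$.

Comparing covolumes, we see that $\bigoplus_j\OO_kv_j$ has index $e\la1$ in $\mathbb M_\ddd$. By Cramer's rule, each $x\in\mathbb M_\ddd\cap B(Y)$ has the form
\[
x=e^{-1}(c_1v_1+\dots+c_{r-1}v_{r-1}),\qquad c_j\in\OO_k,\quad|c_j|\la R.
\]
We enlarge the double sum in \eqref{eShift} to a sum over all such $e$ and $(c_j)$, and over all $(v_j)\in B(Z)^{r-1}$. There are $\la R^m$ choices of $e$ and $(c_j)$. The number of $(v_j)$ is
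\[
\ll Z^{n(r-1)}\la D^{(1/m-1/n)n(r-1)}=D.
\]
Since $H^{n-m}R^mD=H^n$, it suffices to save $R^{1/4}$ on average in the enlarged sum. The terms with $c_2=0$ form a proportion $\la1/R$ and are bounded trivially.

\emph{Step 4: the second moment.} Fix $e$, $(c_j)$ with $c_2\neq0$, and $v_3,\dots,v_{r-1}$. For $u\neq u'$ the map
\[
(v_1,v_2)\mapsto(y,y')=(x+uIv_1,\ x+u'Iv_1)
\]
is an affine bijection of $K^2$, of determinant $(u-u')Ic_2/e$. Fix $y\in B(Y)$. The $y'\in B(Y)$ for which $(y,y')$ comes from $B(Z)^2$ are, if there are any, the points of a convex set in a coset of a subgroup of finite index in $\OO$. So \eqref{eSimple} gives
\[
\sum_{v_1,v_2\in B(Z)}b(y)b(y')\la Y^{2n}/P\leq Z^{2n}/R.
\]
Adding the terms $u=u'$, we obtain
\[
\E_{v_1,v_2\in B(Z)}\Big|\E_{u\leq U}b(x+uIv_1)\Big|^2\la1/U+1/R\ll R^{-1/2}.
\]
Cauchy--Schwarz now gives the required saving.
\end{proof}

For the rest of this section fix $\lambda_j\in\mathcal A_j$ for $j<i$, and put $\mathcal A=\lambda_1\cdots\lambda_{i-1}\mathcal A_i$. Every $\lambda\in\mathcal A$ satisfies $|\lambda|\leq A^t$, so $\lambda B(H_0)\subset B(H)$. We want a weight $W$ with
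\begin{equation}\label{eOne}
\sum_{\alpha\in B(H_0)}\Big|\E_{\lambda\in\mathcal A}W(\lambda\alpha)-1\Big|\la H_0^nA^{-1/(4n)}.
\end{equation}

\begin{lemma}\label{lFree}
If $i$ is free, the weight of Lemma~\ref{lWeight} satisfies \eqref{eOne}.
\end{lemma}

\begin{proof}
Put $b_\lambda(\alpha)=(W(\lambda\alpha)-1)\one_{B(H_0)}(\alpha)$ and $g=\E_\lambda b_\lambda$. We use the inner product $H_0^{-n}\sum_{\alpha\in\OO}$ and its norm. Let $\gamma_\lambda=\N\lambda/\lambda\in\OO$. Let $\mathcal T_\lambda$ be the average of the translations by $c\gamma_\lambda$, over $c\in\OO_k$ with $|c|\leq H_0A^{-tn}$. These translations fix $W(\lambda\alpha)$ and have length at most $H_0/A$. So $\langle b_\lambda-\mathcal T_\lambda b_\lambda,g\rangle\la1/A$. Since $\mathcal T_\lambda$ is self-adjoint,
\[
\|g\|^2=\E_\lambda\langle b_\lambda,g\rangle\la A^{-1}+\Big(\E_\lambda\|\mathcal T_\lambda g\|^2\Big)^{1/2}.
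\]
The $\mathcal T_\lambda$ are Fourier multipliers, so Plancherel's theorem and H\"older's inequality give
\[
\Big(\E_\lambda\|\mathcal T_\lambda g\|^2\Big)^r\leq\|g\|^{2r-2}\E_{\kappa_1,\dots,\kappa_r\in\mathcal A}\|\mathcal T_{\kappa_1}\cdots\mathcal T_{\kappa_r}g\|^2.
\]

The elements $\gamma_{\kappa_1},\dots,\gamma_{\kappa_r}$ are linearly dependent over $k$ exactly when the determinant of $(\sigma^a\kappa_j^{-1})_{1\leq a,j\leq r}$ vanishes. As $i$ is free, $L_ik=K$, so $L_i$ contains a $k$-basis of $K$. After clearing denominators, dependence is therefore a non-trivial polynomial condition. It holds for a proportion $\la1/A$ of the tuples.

For any other tuple, $\mathcal T_{\kappa_1}\cdots\mathcal T_{\kappa_r}$ averages over the points of the full lattice $\bigoplus_j\OO_k\gamma_{\kappa_j}$ in a convex set. There are $\gg H^nA^{-O(1)}$ such points. Multiplication by $\lambda$ preserves convexity and takes lattices to lattices. So, pointwise,
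\[
\mathcal T_{\kappa_1}\cdots\mathcal T_{\kappa_r}b_\lambda\ll A^{O(1)}\disc_H(W-1)\la1/A.
\]
This function is supported in $B(O(H_0))$. Since $\|g\|\la1$, we conclude that $\|g\|^2\la A^{-1/(2r)}$. Now \eqref{eOne} follows from Cauchy--Schwarz.
\end{proof}

\subsection{The remaining indices}
If $i$ is not free, we settle for a smooth divisor of about half the size.

\begin{lemma}\label{lHalf}
Put $D=(H/P)^{n/2}$. There is a function $W:\OO\to\R_{\geq0}$, depending only on $\Delta\xi$, such that $W\la1$ on $B(H)$ and \eqref{eOne} holds for every choice of $\lambda_1,\dots,\lambda_{i-1}$. If $W(\xi)\neq0$, then $\Delta\xi$ is non-zero and is divisible by an ideal in $\mathcal D_{2i}(D)$.
\end{lemma}

\begin{proof}
Discard from $\mathcal D_{2i}(D)$ every ideal that divides a non-zero element $\Delta(\lambda'v)$, where $\lambda,\lambda'\in B(A^t)\setminus\{0\}$, $v\in B(H)$ and $\lambda v\in k$. Since $[k:\Q]\leq n/3$, we discard $\ll A^{O(1)}H^{n/3}$ ideals, a negligible proportion. Call the remaining set $\mathcal D$. Put
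\[
W(\xi)=\E_{\ddd\in\mathcal D}\N\ddd\,\one_\ddd(\Delta\xi)
\]
if $\Delta\xi\neq0$, and $W(\xi)=0$ otherwise. Let $V$ be the volume of $\{|x|\leq H_0\}$.

Take $\lambda\in\mathcal A$. For a prime $\pp\mid\ddd$, the condition $\pp\mid\Delta(\lambda\alpha)$ is a linear equation over $\mathbb F_{\N\pp}$ in the residues of $\alpha$ modulo $\pp$ and $\sigma^{-1}\pp$. Both coefficients are non-zero, as $\N\lambda<P$. So $\{\alpha:\ddd\mid\Delta(\lambda\alpha)\}$ has index $\N\ddd$. It contains the ideal $\ddd\,\sigma^{-1}\ddd$, so it has $\rho_n\ll H/P$. The $\alpha$ with $\lambda\alpha\in k$ have total weight $\ll DA^{O(1)}H^{n/3}$ in the average defining $W$. Hence \eqref{eLat} gives
\begin{equation}\label{eFirst}
\sum_{\alpha\in B(H_0)}W(\lambda\alpha)-V\ll H^n/P.
\end{equation}

Now take $\lambda,\lambda'\in\mathcal A$ with $\lambda/\lambda'\notin k$. For $\ddd,\ddd'\in\mathcal D$ put
\[
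\Gamma=\{\alpha\in\OO:\ddd\mid\Delta(\lambda\alpha),\ \ddd'\mid\Delta(\lambda'\alpha)\}.
\]
Let $\pp\mid\ddd$ and $\pp'\mid\ddd'$ lie above the same rational prime. As $\sigma^2\neq1$, their equations involve the same two residues only if $\pp=\pp'$. In that case they are still independent, because $\lambda\,\sigma\lambda'-\lambda'\sigma\lambda$ is non-zero and has norm less than $P$. So $\Gamma$ has index $\N\ddd\,\N\ddd'$, and $\rho_1(\Gamma)\ll H/P$.

Let $v\in\Gamma\cap B(H)$ be non-zero. The elements $\Delta(\lambda v)$ and $\Delta(\lambda'v)$ do not both vanish, since $\lambda/\lambda'\notin k$. By the choice of $\mathcal D$, neither of them vanishes. So a given $v$ lies in $\Gamma$ for only $O(1)$ pairs $(\ddd,\ddd')$. Apply \eqref{eLat} to each $\Gamma$ and sum the errors according to a shortest vector $v$. The omitted term $\alpha=0$ contributes $O(D^2)$, and we obtain
\begin{equation}\label{eSecond}
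\sum_{\alpha\in B(H_0)}W(\lambda\alpha)W(\lambda'\alpha)-V\la D^2+\sum_{0<|v|\ll H/P}(H/|v|)^{n-1}\ll H^n/P.
\end{equation}

Since $L_i\not\subset k$, the condition $\lambda\,\sigma\lambda'=\lambda'\sigma\lambda$ holds for a proportion $\la1/A$ of the pairs. For these we use $W\la1$. With \eqref{eFirst} and \eqref{eSecond} this gives
\[
\sum_{\alpha\in B(H_0)}\Big|\E_\lambda W(\lambda\alpha)-1\Big|^2\la H_0^n/A,
\]
and \eqref{eOne} follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pWeights}]
Take $W_i$ from Lemma~\ref{lWeight} if $i$ is free, and from Lemma~\ref{lHalf} otherwise. Then (a) holds. Since $\sigma_i$ fixes $\lambda_j$ for $j>i$,
\[
\Delta_i(\lambda_1\cdots\lambda_t\alpha)=\lambda_{i+1}\cdots\lambda_t\,\Delta_i(\lambda_1\cdots\lambda_i\alpha).
\]
Different weights use different classes of primes, so (b) follows. For (c), note that $\lambda_t$ occurs only in the last factor. By \eqref{eOne} and (a), the average over $\lambda_t$ lets us replace that factor by $1$ with an acceptable error. We then remove $W_{t-1},\dots,W_1$ in the same way.
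\end{proof}

\section{Character sums along lines}\label{sLines}
For each good $\xi$ fix ideals $\ddd_1,\dots,\ddd_t$ as in the definition, and put $\ddd=\ddd_1\cdots\ddd_t$. A \emph{segment} is a pair $e=(\xi,h)$, where $\xi$ is good, $1\leq h\leq H$, and $h$ is coprime to $\N\ddd$. There are $O(H^{n+1})$ segments. Put
\[
\Phi(\xi,h)=\E_{1\leq u\leq T}\leg{\xi+uh}{\qq(\xi,h)}.
\]

\begin{prop}\label{pLarge}
There is $\eta_1>0$, depending only on $n$, such that for large $H$ at most $H^{n+1/2}$ segments satisfy $|\Phi(\xi,h)|\geq H^{-\eta_1}$.
\end{prop}

We separate the smooth part of the modulus from the rest. Each $\pp\mid\ddd$ has prime norm $p$, and there is a unique $a\in\Z/p\Z$ with $\xi\equiv ah\bmod\pp$. The set $z(e)$ of these points $(p,a)$ is the \emph{label} of $e$. Its size is bounded in terms of $n$. For any set $z$ of points put $\N z=\prod_{(p,a)\in z}p$.

The cofactor $(\Delta_i\xi)\ddd_i^{-1}$ has norm $O(P^n)$ if $i$ is free, and $O((HP)^{n/2})$ otherwise. Divide the indices into two groups. If two indices are not free, one of them forms the second group. Otherwise the second group is empty. Let $\ccc_j$ be the part coprime to $2h$ of the product of the cofactors in group $j$. Then
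\[
\qq(\xi,h)=\ddd\ccc_1\ccc_2,\qquad\N\ccc_j\ll H^{n/2}P^{nt}.
\]
The \emph{ends} of $e$ are the two triples $(j,\ccc_j,\xi/h\bmod\ccc_j)$. The number of possible ends is $O(H^nP^{2nt})$, hence at most $H^{n+1/4}$. For an end $v=(j,\ccc,\beta)$ put $x_v(u)=\leg{u+\beta}{\ccc}$. If $e$ has ends $v$ and $v'$, then
\begin{equation}\label{ePhi}
\Phi(e)=\pm\E_{u\leq T}\chi_{z(e)}(u)x_v(u)x_{v'}(u)+O(1/P).
\end{equation}
The error accounts for the vanishing Legendre symbols. There are far fewer ends than segments, and this will let us eliminate the functions $x_v$. We also need to know that a large part of a label almost determines the segment.

\begin{lemma}\label{lMult}
Let $z$ be a set of points with $\N z\gg(H/P)^n$. Then $O(P^{2n+3})$ segments $e$ satisfy $z\subset z(e)$.
\end{lemma}

\begin{proof}
We may assume that $z$ lies in some label, so it has $O(1)$ points, above distinct primes. Suppose $z\subset z(\xi,h)$. For each $(p,a)\in z$ there are $i$ and $\pp\mid p$ with $\xi\equiv\sigma_i\xi\equiv ah\bmod\pp$. Thus $\xi\equiv ah\bmod\pp\,\sigma_i^{-1}\pp$. There are $O(1)$ possibilities for the product $\mathfrak n$ of these ideals, and we fix one. It has norm $(\N z)^2\gg(H/P)^{2n}$.

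For two such segments we have $\xi h'-\xi'h\in\mathfrak n$. So this element is zero or has length $\gg H^2/P^2$. Cover the range of $(\xi,h)$ by $O(P^{2n+2})$ cubes of side $cH/P^2$, with $c$ small. Within one cube the ratio $\xi/h$ is then constant.

The segments with a given ratio are multiples $(g\xi_0,gh_0)$ of one primitive pair. As $g$ is coprime to $\ddd_1$, we have $\ddd_1\mid\Delta_1\xi_0\neq0$. The index $1$ is free, so $|\xi_0|\gg H/P$. Hence $g\ll P$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pLarge}]
Put $M=8(n+2)$. By Lemma~\ref{lVdC} there is $c=c(n)>0$ such that
\begin{equation}\label{eOrth}
\E_{u\leq T}\chi_z(u)\ll P^{-c}
\end{equation}
whenever $z$ is non-empty and is a sum of at most $2M$ labels. Choose $\eta_1$ so small that $\mu=H^{-\eta_1}$ satisfies
\begin{equation}\label{eMu}
P^{-1}+P^{-c}+H^{-1/16}=o(\mu^{2M}).
\end{equation}
Let $\mathcal E$ be the set of segments with $|\Phi|\geq\mu$. By \eqref{ePhi}, each $e\in\mathcal E$ has a sign $\varepsilon(e)$ with
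\begin{equation}\label{eBias}
\varepsilon(e)\E_u\chi_{z(e)}(u)x_v(u)x_{v'}(u)\geq\mu/2.
\end{equation}

\emph{Case 1: at most one index is not free.} The second end then has $x_{v'}=1$. Suppose that the segments of $\mathcal E$ with first end $v$ carry $q$ distinct labels. Sum \eqref{eBias} over one segment for each label. Cauchy--Schwarz and \eqref{eOrth} give $q^2\mu^2\ll q+q^2P^{-c}$, so $q\ll\mu^{-2}$. By Lemma~\ref{lMult},
\[
|\mathcal E|\ll H^{n+1/4}\mu^{-2}P^{2n+3}=o(H^{n+1/2}).
\]

\emph{Case 2: two indices are not free.} As the index $1$ is free, every label now satisfies
\begin{equation}\label{eBig}
\N z(e)\gg(H/P)^{2n}.
\end{equation}
Suppose $|\mathcal E|>H^{n+1/2}$. Regard $\mathcal E$ as the edge set of a bipartite multigraph whose vertices are the ends. Repeatedly delete vertices of degree less than $H^{1/4}$. A non-empty graph of minimum degree at least $H^{1/4}$ remains.

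Let $w=(v_0,e_1,v_1,\dots,e_M,v_M)$ be the stationary random walk on this graph. Put $z(w)=\sum_jz(e_j)$ and $\varepsilon(w)=\prod_j\varepsilon(e_j)$. For each $u$, the operator
\[
(\mathcal M_uf)(v)=\frac1{\deg v}\sum_{e\text{ joining }v\text{ to }v'}\varepsilon(e)\chi_{z(e)}(u)f(v')
\]
is self-adjoint for the stationary measure. The function $x^u:v\mapsto x_v(u)$ has norm at most $1$, and \eqref{eBias} gives $\E_u\langle x^u,\mathcal M_ux^u\rangle\geq\mu/2$. Since $M$ is even, the spectral theorem and H\"older's inequality yield
\[
(\mu/2)^M\leq\E_u\langle x^u,\mathcal M_u^Mx^u\rangle=\E_u\E_w\varepsilon(w)\chi_{z(w)}(u)x_{v_0}(u)x_{v_M}(u).
\]
Condition on $(v_0,v_M)$, and remove the last two factors by Cauchy--Schwarz. If $w'$ is a conditionally independent walk with the same endpoints, then \eqref{eOrth} gives
\[
(\mu/2)^{2M}\leq\Pr\big(z(w)=z(w')\big)+O(P^{-c}).
\]
Let $z^*(v_0,v_M)$ be a most likely value of $z(w)$ given the endpoints. The probability above is at most $\Pr(z(w)=z^*(v_0,v_M))$. We will contradict \eqref{eMu} by proving
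\begin{equation}\label{eClaim}
\Pr\big(z(w)=z^*(v_0,v_M)\big)\ll H^{-1/16}.
\end{equation}

From now on we condition on $v_0$. Put $\pi_j(v)=\Pr(v_j=v)/\deg v$. This is the probability that $e_{j+1}$ is a given edge leaving $v$. By the bound on the minimum degree,
\[
\sum_v\pi_j(v)\leq H^{-1/4}.
\]
The graph has $O(H^{n+1})$ edges, so $\pi_M(v_M)<H^{-n-2}$ has probability $O(1/H)$. Also $\pi_0(v_0)\leq1$. By the choice of $M$, every other walk has an index $j<M$ with
\begin{equation}\label{eFlat}
\pi_j(v_j)\leq H^{1/8}\pi_{j+1}(v_{j+1}).
\end{equation}
So it suffices to fix $j$ and bound the probability that \eqref{eFlat} and $z(w)=z^*(v_0,v_M)$ both hold.

Given the step $(v_j,e_{j+1},v_{j+1})$, the earlier and later parts of the walk are independent. Their laws depend only on $v_j$ and on $v_{j+1}$, respectively. We may therefore sample in advance an earlier part for each possible $v_j$ and a later part for each possible $v_{j+1}$, and fix these choices. The equation $z(w)=z^*(v_0,v_M)$ then takes the form
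\[
z(e_{j+1})=\phi(v_j)+\phi'(v_{j+1}),
\]
where $\phi(v)$ and $\phi'(v)$ are fixed sets of $O(1)$ points. By \eqref{eBig}, one of the sets
\[
z=z(e_{j+1})\cap\phi(v_j),\qquad z=z(e_{j+1})\cap\phi'(v_{j+1})
\]
has $\N z\gg(H/P)^n$. By Lemma~\ref{lMult}, the first alternative leaves $O(P^{2n+3})$ edges for each $v_j$, and the second leaves $O(P^{2n+3})$ edges for each $v_{j+1}$. Using \eqref{eFlat} for the second alternative, we find that the total probability is
\[
\ll P^{2n+3}\Big(\sum_v\pi_j(v)+H^{1/8}\sum_v\pi_{j+1}(v)\Big)\ll P^{2n+3}H^{-1/8}\leq H^{-1/16}.
\]
This proves \eqref{eClaim} and the proposition.
\end{proof}

\section{Linear sums}\label{sLinear}
We now prove Proposition~\ref{pLinear}. We may assume that $X$ is large. Choose $H$ so that $H_0\asymp X^{1/n}$ and $\mathcal F(X)\subset\{|x|\leq H_0/2\}$. If $\N\mm>A$, the sum has $O(X/A)$ bounded terms and we are done. So assume $\N\mm\leq A$.

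Put $f(\alpha)=\psi(\alpha)J(\alpha)$ if $\alpha\in\mm\cap\mathcal F(X)$ is coprime to $F$, and $f(\alpha)=0$ otherwise. By \eqref{eDef}, the sum to be estimated is $\sum_{\alpha\in\OO}f(\alpha)$. For $\lambda_i\in\mathcal A_i$ put
\[
\lambda=\lambda_1\cdots\lambda_t,\qquad\ell=\N\lambda,\qquad\Omega(\alpha)=\one_{(\alpha,\ell)=1}\prod_{i=1}^tW_i(\lambda_1\cdots\lambda_i\alpha).
\]
The integer $\ell$ has at most $t$ distinct prime factors, each at least $A$. So $O(H_0^n/A)$ elements of $B(H_0)$ fail to be coprime to $\ell$. Proposition~\ref{pWeights} now gives
\begin{equation}\label{eInsert}
\sum_\alpha f(\alpha)-\E_{\lambda_1,\dots,\lambda_t}\sum_\alpha f(\alpha)\Omega(\alpha)\la H_0^nA^{-1/(4n)}.
\end{equation}

Fix $\lambda_1,\dots,\lambda_t$ and put $Q=F\ell^2\,\N\mm$, so that $Q<P$. Let $h$ run over the positive multiples of $Q$ up to $H/P^4$. There are $\gg H/P^5$ of them. Translation by $h/\lambda$ preserves the class of $\alpha$ modulo $F\ell\,\N\mm$. It changes $\lambda_1\cdots\lambda_i\alpha$ by $h/(\lambda_{i+1}\cdots\lambda_t)$, which is fixed by $\sigma_i$. So it preserves $\Omega$, and
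\[
\sum_\alpha f(\alpha)\Omega(\alpha)=\sum_\alpha\Omega(\alpha)\E_h\E_{1\leq u\leq T}f(\alpha+uh/\lambda).
\]
Here $|uh/\lambda|\ll A^{O(1)}H/P$, so all the shifts have length at most $H_0/A$. The $\alpha$ within this distance of the boundary of $\mathcal F(X)$ contribute $\la H_0^n/A$.

Consider any other $\alpha$ that gives a non-zero term. All its shifts lie in $\mathcal F(X)$, and $\psi$ and $\one_\mm$ are constant on them. Moreover $\alpha$ is coprime to $2\ell$, and $\xi=\lambda\alpha$ is good by Proposition~\ref{pWeights}(b). Lemma~\ref{lLine} therefore gives
\[
\E_{u\leq T}f(\alpha+uh/\lambda)\ll|\Phi(\xi,h)|
\]
whenever $(\xi,h)$ is a segment. The $O(1)$ primes dividing $\N\ddd$ exceed $Q$ and are at least $P$. So $(\xi,h)$ is a segment for all but a proportion $O(1/P)$ of the $h$. The map $\alpha\mapsto\xi$ is injective, and Proposition~\ref{pLarge} yields
\[
\sum_\alpha f(\alpha)\Omega(\alpha)\la H_0^n\big(A^{-1}+P^{-1}+H^{-\eta_1}\big)+\frac{H^{n+1/2}}{H/P^5}.
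\]
The last term is $O(H_0^n/A)$. Together with \eqref{eInsert} this gives
\[
\sum_\alpha f(\alpha)\la X\big(A^{-1/(4n)}+H^{-\eta_1}\big).
\]
Since $A$ is a positive power of $H$ with exponent depending only on $n$, Proposition~\ref{pLinear} follows. This completes the proof of Theorem~\ref{tMain}.\qed

\section{Densities}
We deduce Theorem~\ref{tDens}. Take $\psi=1$ on $(\OO/F\OO)^\times$. Under the assumption on units, a principal ideal has exactly one totally positive generator modulo $V_K^2$. So $s_\pp=\prod_{\sigma\in S}\spin(\sigma,\pp)$ for principal $\pp\nmid F$, and $s_\pp=0$ for all other $\pp$.

All but $O(X^{1/2})$ of the principal primes of norm at most $X$ are unramified, of degree one and coprime to $F$. For these every $\spin(\sigma_i,\pp)$ is $\pm1$, and the condition in Theorem~\ref{tDens} has indicator function
\[
2^{-t}\prod_{i=1}^t\big(1+e_i\spin(\sigma_i,\pp)\big)=2^{-t}\sum_{E\subset\{1,\dots,t\}}\ \prod_{i\in E}e_i\spin(\sigma_i,\pp).
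\]
A non-empty subset of an admissible set is admissible with the induced ordering. By Theorem~\ref{tMain}, each non-empty $E$ contributes $O(X^{1-\theta}+X^{1/2})$ to the sum over $\pp$. There are $\gg X/\log X$ principal primes of norm at most $X$, so the density is $2^{-t}$.

Finally, if $\sigma$ has even order $n\geq6$, then $\sigma^2$ has order at least $3$ and $\sigma\notin\langle\sigma^2\rangle$. So $\{\sigma^2,\sigma\}$ is admissible.\qed

\end{document}
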